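\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\GL}{\operatorname{GL}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}

\title[Maslov and Liouville classes of Lagrangian surfaces]{Maslov and Liouville Classes of Non-orientable Lagrangian Surfaces in $\C^2$}
\author{Claude}
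\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all pairs of Maslov and Liouville classes carried by closed non-orientable Lagrangian surfaces in $\C^2$ and, more generally, in the symplectic cylinder of capacity $R$. Beyond the known topological restrictions there is exactly one condition: some loop of Maslov index one must have action between $0$ and $R/3$. This is a sharp non-squeezing theorem in every genus. It implies that every closed surface with a Lagrangian embedding in $\C^2$ has a monotone one. We also find the optimal constant in the corresponding inequality for the ball, and construct a monotone Lagrangian surface of infinite relative Gromov width.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Equip $\C^2$ with the symplectic form $\omega=d\lambda$, where $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$. A Lagrangian embedding $f\colon N\to\C^2$ of a closed connected surface has two classical invariants. The \emph{Maslov class} $\mu\in H^1(N;\Z)$ records the rotation of the tangent planes along loops. The \emph{Liouville class} $a=[f^*\lambda]\in H^1(N;\R)$ records the symplectic areas which these loops enclose. We say that a pair of classes $(\mu,a)$ is \emph{realized} in an open set $U\subset\C^2$ if it comes from a Lagrangian embedding with image in $U$.

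Several basic rigidity theorems are restrictions on such pairs. Gromov \cite{Gr} proved that $a\ne0$. Viterbo \cite{Vi} and Polterovich \cite{Po} determined the Maslov class of a torus. Sikorav \cite{Si} showed that the size of $U$ constrains $a$. The sets of realizable Liouville classes are instances of Eliashberg's shape invariant \cite{El}. These results lead to the following problem.

\begin{question}\label{q:main}
Which pairs $(\mu,a)$ are realized in $\C^2$, and how wide must a symplectic cylinder be to realize a given pair?
\end{question}

\begin{notation}\hfill
\begin{itemize}
\item The coordinates on $\C^2$ are $(z,w)$. For $0<R\le\infty$ we write
\[
Z(R)=\{\pi|z|^2<R\},\qquad B(R)=\{\pi|z|^2+\pi|w|^2<R\}.
\]
\item We view $\mu$ and $a$ as homomorphisms on $H_1(N;\Z)$. A counterclockwise factor circle of a product torus has Maslov index $2$.
\item An embedding is \emph{monotone} if $a=b\mu$ for some $b>0$.
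\end{itemize}
\end{notation}

An orientable $N$ must be a torus, and in this case the answer is known.

\begin{theorem}{\normalfont (Viterbo \cite{Vi}, Polterovich \cite{Po}, Sikorav \cite{Si}, Hind--Opshtein \cite{HO})}\label{thm:tori}
A pair $(\mu,a)$ on the torus is realized in $Z(R)$ if and only if $\mu$ is even and there is a class $c$ with $\mu(c)=2$ and $0<a(c)<R$.
\end{theorem}

For tori the corresponding problem has also been solved for balls, polydiscs and various other toric domains \cite{HO,HZ,HK}. Much less is known about the remaining surfaces. Their topological types were determined in \cite{Gi,Au,Sh}. Further constructions were given by Mikhalkin \cite{Mi} and Matessi \cite{Ma}, and Cieliebak and Mohnke \cite{CM} bounded the smallest area of a disc with boundary on such a surface in $\CP^2$. We answer Question~\ref{q:main} for all of these surfaces.

\begin{theorem}\label{thm:main}
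Let $N$ be a closed connected non-orientable surface and let $0<R\le\infty$. A pair $(\mu,a)$ on $N$ is realized in $Z(R)$ if and only if the following conditions hold.
\begin{enumerate}
\item The Euler characteristic $\chi(N)$ is a negative multiple of $4$.
\item The reduction of $\mu$ modulo $2$ is $w_1(N)$.
\item There is a class $c\in H_1(N;\Z)$ with $\mu(c)=1$ and $0<a(c)<R/3$.
\end{enumerate}
\end{theorem}

Comparison with Theorem~\ref{thm:tori} might suggest the bound $R/2$ for a loop of Maslov index one. The correct bound is smaller. It depends neither on the genus nor on the other periods of $a$. For $R=\infty$ the theorem takes the following form.

\begin{corollary}\label{cor:plane}
Suppose that \textup{(1)} and \textup{(2)} hold. Then $(\mu,a)$ is realized in $\C^2$ if and only if $\mu$ is primitive and $a$ is not of the form $b\mu$ with $b\le0$. In particular, every closed connected surface with a Lagrangian embedding in $\C^2$ has a monotone one.
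\end{corollary}

Monotone non-orientable surfaces of negative Euler characteristic were constructed in $\CP^2$ and $\CP^1\times\CP^1$ by Abreu and Gadbled \cite{AG}. We are not aware of earlier monotone examples in $\C^2$.

For the existence statement we first reduce the problem to a two-parameter family of classes (\S\ref{sec:mcg}). We then realize these classes by chains of two explicit blocks (\S\ref{sec:constr}). The blocks are made from tropical Lagrangian pairs of pants, whose ends are closed up using as little room as possible. The inequality in (3) is proved in \S\ref{sec:discs} by the neck-stretching method of \cite{CM}.

There are two further results. In \S\ref{sec:ball} we show that in the ball the constant $3$ improves to $5$, and no further. In \S\ref{sec:width} we construct a monotone surface of infinite relative Gromov width. Thus the known finiteness theorems for monotone Lagrangians do not extend to minimal Maslov number one.

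\section{Connections with the mapping class group}\label{sec:mcg}

Realizability is unchanged if we pull back $(\mu,a)$ by a diffeomorphism of $N$. In this section we use this freedom to simplify $a$. We assume that $N$ is non-orientable with $\chi(N)=-4m$, where $m\ge1$. Put
\[
H=H_1(N;\Z)\cong\Z^{4m+1}\oplus\Z/2,
\]
and write $x\cdot y\in\Z/2$ for the intersection number modulo $2$.

\begin{theorem}{\normalfont (McCarthy--Pinkall \cite{MP}, Gadgil--Pancholi \cite{GP})}\label{thm:MP}
Every automorphism of $H$ which preserves the intersection pairing modulo $2$ is induced by a diffeomorphism of $N$.
\end{theorem}

The element $t\in H$ of order two is the sum of the cores of the crosscaps. It satisfies $t\cdot x=x\cdot x=w_1(x)$ for all $x$. Suppose that $\mu$ reduces to $w_1$ and that $\mu(c)=1$. Then $c\cdot c=c\cdot t=1$ and $t\cdot t=0$, so
\begin{equation}\label{eq:split}
H=\Z c\oplus\langle t\rangle\oplus K,\qquad K=\{x\in H:\mu(x)=0,\ x\cdot c=0\}.
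\end{equation}
The group $K$ is free of rank $4m$ and is orthogonal to $c$ and $t$. The pairing on $K/2K$ is alternating and non-degenerate, and $a(K)=a(\ker\mu)$.

\begin{definition}
An \emph{adapted system} for $\mu$ consists of a class $c$ with $\mu(c)=1$ and a basis $e_1,\dots,e_{4m}$ of $K$ which reduces to a symplectic basis of $K/2K$. Here $e_{2i-1}$ is paired with $e_{2i}$. The \emph{period vector} of $a$ in this system is $(a(c),a(e_1),\dots,a(e_{4m}))$.
\end{definition}

By \eqref{eq:split} and Theorem~\ref{thm:MP}, any two adapted systems are related by a diffeomorphism, even if they belong to different classes $\mu$. Hence \emph{two pairs with the same period vector differ by a diffeomorphism}.

The subgroup $a(\ker\mu)\subset\R$ is either cyclic or dense, and we treat the two cases separately.

\begin{lemma}\label{lem:normal}
Suppose that $\mu$ reduces to $w_1$ and that $\mu(c)=1$.
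\begin{enumerate}
\item[(a)] If $a(\ker\mu)=A\Z$ with $A\ge0$, then some adapted system has period vector $(a(c),A,0,\dots,0)$.
\item[(b)] If $a(\ker\mu)$ is dense and $b\in\R$, then there are adapted systems with period vectors arbitrarily close to $(b,0,\dots,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use throughout that $\GL_n(\Z)\to\GL_n(\Z/2)$ is onto. In particular, $c$ extends to an adapted system, which proves (a) for $A=0$.

If $A>0$, then $\ell=a/A$ maps $K$ onto $\Z$. Modulo $2$ it is the pairing with a non-zero vector $\bar e_2$. Extend this vector to a symplectic basis $\bar e_1,\dots,\bar e_{4m}$. Then $\bar e_2,\dots,\bar e_{4m}$ form a basis of $\ker\ell$ modulo $2$, so they lift to a basis of $\ker\ell$. Any lift of $\bar e_1$ has odd value under $\ell$, and adding an element of $2K$ makes this value $1$. This proves (a).

In case (b), any basis of $K$ contains two vectors whose periods are linearly independent over $\mathbb Q$. The Euclidean algorithm makes these two periods non-zero and arbitrarily small. Subtracting multiples of one of the two vectors from the other basis vectors makes all periods small.

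Now fix a finite subset of $\GL_{4m}(\Z)$ which maps onto $\GL_{4m}(\Z/2)$. One of its elements makes our basis symplectic modulo $2$, and it enlarges the periods by a bounded factor only. Finally, replacing $c$ by $c+2x$ with $x\in K$ does not change $K$. By density, it can bring $a(c)$ arbitrarily close to $b$.
\end{proof}

\section{Obstructions}\label{sec:obstr}

A loop of Lagrangian planes has even Maslov index exactly when it preserves orientation. This gives condition (2) of Theorem~\ref{thm:main}. Condition (1) is also known.

\begin{theorem}{\normalfont (Givental \cite{Gi}, Audin \cite{Au}, Shevchishin \cite{Sh})}\label{thm:topology}
A closed connected non-orientable surface has a Lagrangian embedding in $\C^2$ if and only if its Euler characteristic is a negative multiple of $4$.
\end{theorem}

In particular, all these surfaces carry hyperbolic metrics. Cieliebak and Mohnke observe in the introduction to \cite{CM} that a negatively curved Lagrangian surface in $\CP^2$ bounds a disc whose area is positive and at most one sixth of the area of a line. We need a version of this statement which keeps track of Maslov indices and of the divisor at infinity.

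\begin{proposition}\label{prop:discs}
Let $L\subset\C^2$ be a closed connected Lagrangian surface with $\chi(L)<0$, and let $R<\infty$.
\begin{itemize}
\item If $L\subset Z(R)$, then there are $c_1,c_2,c_3\in H_1(L;\Z)$, not necessarily distinct, with $\mu(c_i)=1$, $a(c_i)>0$ and $\sum a(c_i)<R$.
\item If $L\subset B(R)$, then the same holds with five classes.
\end{itemize}
\end{proposition}

The proof is given in \S\ref{sec:discs}. The first assertion gives condition (3) for finite $R$. It also gives it for $R=\infty$, because $L$ is compact.

\section{Constructions}\label{sec:constr}

Throughout this section we fix numbers $0<\delta<\eta<b$. We first work in $T^*\TT^2$, with coordinates $q\in\R^2/\Z^2$ and $p\in\R^2$ and with the Liouville form $\lambda_T=p_1\,dq_1+p_2\,dq_2$. For a Lagrangian surface in $T^*\TT^2$, let $a_T$ be the class of $\lambda_T$. Let $\mu_T$ be the Maslov class in the trivialization given by the complex coordinates $p_j+iq_j$.

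\subsection{Lagrangian vertices}

The basic ingredient is the Lagrangian pair of pants of Mikhalkin \cite{Mi} and Matessi \cite{Ma}. The following version is essentially \cite[Theorem 4.9]{SS}. We include a proof because property (ii) is needed for paths as well as for loops.

\begin{lemma}\label{lem:vertex}
Let $u_1,u_2,u_3\in\Z^2$ have sum zero, and suppose that $d=|\det(u_1,u_2)|\ne0$. Write $u_j=n_jv_j$ with $v_j$ primitive and $n_j\ge1$. Then there is a connected properly embedded Lagrangian surface $V\subset T^*\TT^2$ with $\chi(V)=-d$ and with the following properties.
\begin{enumerate}
\item[(i)] For suitable $t_j\in\R/\Z$, the part of $V$ in $\{|p|\ge\delta\}$ is the union of the three sets
\[
\{\langle u_j,q\rangle=t_j,\ p\in\R_+v_j,\ |p|\ge\delta\}.
\]
The $j$-th set consists of $n_j$ half-cylinders, called the ends in the direction $v_j$.
\item[(ii)] Let $\gamma$ be a path in $V$ which is either closed or has both endpoints on ends in the same direction. Then $\int_\gamma\lambda_T=0$, and the tangent planes along $\gamma$ form a loop of Maslov index zero.
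\end{enumerate}
\end{lemma}

\begin{proof}
Put $x=e^{2\pi(p_2+iq_1)}$ and $y=e^{2\pi(-p_1+iq_2)}$. Then
\[
d\lambda_T=\frac1{4\pi^2}\operatorname{Im}\left(\frac{dx}{x}\wedge\frac{dy}{y}\right),
\]
so the pair of pants $\{x+y=1\}$ is Lagrangian.

Near the puncture $y=0$ we use $(p_1,q_2)$ as coordinates on this surface. There it is the graph of the closed form $p_2\,dq_2-q_1\,dp_1$, which decays exponentially as $p_1\to+\infty$. The period of this form therefore vanishes, and the form has an exponentially decaying primitive. Cutting off the primitive at large $p_1$ makes the end coincide with $\{q_1=0,\ p_2=0\}$.

The map $(x,y)\mapsto(1/y,-x/y)$ is symplectic, linear in $p$ and affine in $q$, and it permutes the three punctures. So the other two ends can be straightened in the same way. We obtain an embedded Lagrangian pair of pants $P$. Outside a compact set it consists of half-cylinders $\{\langle e,q\rangle=\mathrm{const},\ p\in\R_+e\}$, one for each of
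\[
e=(1,0),\quad(0,-1),\quad(-1,1).
\]
On each of these $\lambda_T$ vanishes and the tangent plane is constant. Since the circles around the ends generate $H_1(P)$, property (ii) holds for $P$. These circles also generate $H_1(\TT^2)$.

Let $Q$ be the integer matrix with $Q(1,0)=u_1$ and $Q(0,-1)=u_2$. For $\eps>0$ the map
\[
\Pi(q,p)=(Q^{\mathsf T}q,\ \eps^{-1}Q^{-1}p)
\]
is a covering of degree $d$ with $\Pi^*\lambda_T=\eps^{-1}\lambda_T$. Set $V=\Pi^{-1}(P)$. Then $\chi(V)=-d$, and $V$ is connected because $\pi_1(P)\to\pi_1(\TT^2)$ is onto. Property (i) holds for small $\eps$. The differential of $\Pi$ is constant and conformally symplectic, so (ii) is inherited from $P$.
\end{proof}

\subsection{Joining two parallel ends}\label{sub:join}

Suppose that $V$ has exactly two ends in a direction $v$. On the hypersurface $\{p=sv:s\in\R\}$ put $t=\langle v,q\rangle\in\R/\Z$. The map $(s,t)$ is a circle fibration, and $\lambda_T$ restricts to $s\,dt$. Hence the preimage of any embedded arc in the $(s,t)$-cylinder is a Lagrangian annulus.

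The two ends lie over the rays $t=t_0$ and $t=t_0+\frac12$ with $s\ge s_0$, where $s_0=\delta/|v|\le\delta$. Replace these rays by an embedded arc from $(s_0,t_0)$ to $(s_0,t_0+\frac12)$. We require the arc to follow the rays near its endpoints, and its interior to lie in the rectangle
\[
s_0<s<b+\eta,\qquad t_0-\tfrac14<t<t_0+\tfrac34.
\]
The area between such an arc and the line $s=s_0$ can be any number in $(0,b+\eta-s_0)$. We choose it to be $b-s_0/2$, so that $\int s\,dt=b$ along the arc. We call the resulting modification of $V$ \emph{joining the ends in the direction $v$}.

Note that the enclosed region fills almost the whole circumference of the cylinder. This is what makes our constants sharp.

\begin{lemma}\label{lem:join}
Let $W$ be obtained from $V$ by joining ends in one or more directions. Then $W$ is an embedded Lagrangian surface with $\chi(W)=\chi(V)$ and $a_T=b\mu_T$.
\end{lemma}

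\begin{proof}
The new annuli and the remaining ends lie over different rays in $\{|p|\ge\delta\}$, so $W$ is embedded. Attaching annuli along their boundaries does not change $\chi$.

The group $H_1(W)$ is generated by $H_1(V)$ and one further loop for each annulus. Both $a_T$ and $\mu_T$ vanish on $H_1(V)$. The further loop follows a lift of the arc and returns through $V$. By Lemma~\ref{lem:vertex}(ii), the return path contributes to neither class. Thus $a_T=b$ on this loop.

Along the lifted arc, the tangent plane is spanned by the constant direction of the circle fibre and the tangent to the arc. The latter turns through the total angle $+\pi$ in the $(s,t)$-plane, whose symplectic form is $ds\wedge dt$. Hence $\mu_T=1$ on the loop.
\end{proof}

\subsection{Passing to $\C^2$ and adding a crosscap}\label{sub:mobius}

For $A\ge0$ define a symplectic embedding $\Phi_A$ of $\{p_1>-2b,\ p_2>-2b-A\}$ into $\C^2$ by
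\[
z=\sqrt{\frac{p_1+2b}{\pi}}\;e^{2\pi iq_1},\qquad
w=\sqrt{\frac{p_2+2b+A}{\pi}}\;e^{2\pi iq_2}.
\]
We have $\Phi_A^*\lambda=\lambda_T+2b\,dq_1+(2b+A)\,dq_2$. The image of the frame $(\partial_{p_j},\partial_{q_j})$ makes one positive turn as $q_j$ increases by $1$. For the image of any Lagrangian surface it follows that
\begin{equation}\label{eq:classes}
\mu=\mu_T+2[dq_1]+2[dq_2],\qquad
a-b\mu=(a_T-b\mu_T)+A[dq_2].
\end{equation}

For $\eps>0$ consider
\begin{equation}\label{eq:mobius}
M_\eps=\left\{\left(re^{i\theta},\ \sqrt{\frac\eps\pi+\frac{r^2}2}\;e^{-2i\theta}\right):r,\theta\in\R\right\}.
\end{equation}
The parametrization is an immersion, and its only identifications are generated by $(r,\theta)\sim(-r,\theta+\pi)$. The form $\lambda$ pulls back to $-(\eps/\pi)\,d\theta$. Thus $M_\eps$ is an embedded Lagrangian M\"obius strip. It comes from \cite{CL} and was used to smooth a conical singularity in \cite[\S4.3]{NS}. It also occurs as a tropical end in \cite{Mi}.

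A circle $r=\mathrm{const}>0$, oriented by $\theta$, has $\mu_T=0$ and winding numbers $(1,-2)$ in $(z,w)$. On this circle we therefore have
\begin{equation}\label{eq:collar}
\mu=-2,\qquad a=-2\eps.
\end{equation}
It follows that the core $\{z=0,\ \pi|w|^2=\eps\}$, oriented counterclockwise, has $\mu=1$ and $a=\eps$.

Now take an end in the direction $(-2,-1)$. It has the form $\{2q_1+q_2=\mathrm{const},\ p=-s(2,1)\}$. The image under $\Phi_A$ of the part with $s<b$ satisfies
\[
\pi|w|^2=b+A+\tfrac12\pi|z|^2,\qquad \arg w=-2\arg z+\mathrm{const}.
\]
Up to a rotation of the $w$-plane, this is a neighbourhood of the core of $M_{b+A}$ with the core removed. Adding the core closes the end smoothly by a M\"obius strip. This does not change the Euler characteristic.

\subsection{Two blocks}\label{sub:blocks}

Let $C=\{\pi|z|^2=2b\}\subset\C$. An end in the direction $(0,1)$ is mapped by $\Phi_A$ to the product of $C$ with a radial ray in the $w$-plane.

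\smallskip\noindent
(a) \emph{The middle block $G$.} Apply Lemma~\ref{lem:vertex} to the vectors
\[
(2,0),\quad(0,2),\quad(-2,-2).
\]
Join the ends in the direction $(1,0)$, and also those in the direction $(-1,-1)$. On the resulting surface $p_1<b+\eta$ and $p_1,p_2>-b-\eta>-2b$. Its image under $\Phi_0$ is a connected Lagrangian surface
\[
G\subset Z(3b+\eta),\qquad\chi(G)=-4.
\]
Outside a compact set, $G$ is the product of $C$ with two opposite rays. By Lemma~\ref{lem:join} and \eqref{eq:classes}, we have $a=b\mu$ on $G$.

\smallskip\noindent
(b) \emph{The end block $E_A$.} Apply Lemma~\ref{lem:vertex} to the vectors
\[
(2,0),\quad(0,1),\quad(-2,-1).
\]
Join the ends in the direction $(1,0)$. Apply $\Phi_A$ to the part with $p_1>-2b$, and close the end in the direction $(-2,-1)$ as in \S\ref{sub:mobius}. The result is a connected non-orientable Lagrangian surface
\[
E_A\subset Z(3b+\eta),\qquad\chi(E_A)=-2.
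\]
Outside a compact set it is the product of $C$ with one ray.

The function $w$ has no zeros on $E_A$. Let $\ell\in H^1(E_A;\Z)$ be its winding number. Then
\[
a=b\mu+A\ell\quad\text{on }E_A.
\]
Indeed, this holds off the core by \eqref{eq:classes}, and restriction to the complement of the core is injective on $H^1(\,\cdot\,;\R)$. The class $\ell$ takes the value $1$ on the core.

\subsection{Closed surfaces with prescribed classes}\label{sub:closed}

\begin{proposition}\label{prop:models}
Let $m\ge1$, $b>0$, $A\ge0$ and $R>3b$. Then $Z(R)$ contains a closed connected non-orientable Lagrangian surface $L$ with $\chi(L)=-4m$ such that $a(\ker\mu)=A\Z$ and some class $c$ has $\mu(c)=1$ and $a(c)=b$.
\end{proposition}

\begin{proof}
Choose $\eta$ so that $3b+\eta<R$. Take $E_0$, then $m-1$ copies of $G$, then $E_A$. Truncate each block to $\{|w|\le\rho\}$, where $\rho$ is so large that only the product ends are cut.

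Rotate and translate each block in the $w$-plane. We can arrange that the discs $\{|w|\le\rho\}$ become disjoint and lie along the real axis in the given order, with each ray pointing along the axis towards a neighbouring disc. Connect consecutive blocks by products of $C$ with real intervals. This gives a closed connected embedded Lagrangian surface $L\subset Z(R)$. It contains a M\"obius strip, and
\[
\chi(L)=-2-4(m-1)-2=-4m.
\]

The blocks form a chain, and consecutive blocks are glued along a single circle. Hence their first homology groups generate $H_1(L)$. By \S\ref{sub:blocks}, the image of $a-b\mu$ is exactly $A\Z$. The core $c$ of the M\"obius strip in $E_0$ has $\mu(c)=1$ and $a(c)=b$. Since $H_1(L)=\Z c\oplus\ker\mu$ and $a-b\mu$ vanishes on $c$, we get $a(\ker\mu)=A\Z$.
\end{proof}

\begin{proposition}\label{prop:dense}
Suppose that conditions \textup{(1)} and \textup{(2)} of Theorem~\ref{thm:main} hold, that $\mu$ is primitive, and that $a(\ker\mu)$ is dense in $\R$. Then $(\mu,a)$ is realized in every non-empty open set $U\subset\C^2$.
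\end{proposition}

\begin{proof}
Take the surface of Proposition~\ref{prop:models} with $A=0$ and Euler characteristic $\chi(N)$. Rescale and translate it into $U$. In any adapted system its period vector is $(b,0,\dots,0)$ for some $b>0$.

In a Weinstein neighbourhood, the graph of a small closed $1$-form $\sigma$ has the same Maslov class, and its Liouville class is shifted by $[\sigma]$. So all period vectors near $(b,0,\dots,0)$ are realized in $U$. By Lemma~\ref{lem:normal}(b), one of them is a period vector of $(\mu,a)$.
\end{proof}

\begin{proof}[Proof of the existence part of Theorem~\ref{thm:main}]
Let $c$ be as in (3). If $a(\ker\mu)$ is dense, apply Proposition~\ref{prop:dense}. Otherwise $a(\ker\mu)=A\Z$ for some $A\ge0$. Apply Proposition~\ref{prop:models} with this $A$ and with $b=a(c)$. By Lemma~\ref{lem:normal}(a), both the given pair and the pair carried by $L$ admit the period vector $(b,A,0,\dots,0)$. They are therefore related by a diffeomorphism $N\to L$, which is the required embedding.
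\end{proof}

\section{A surface in $Z(R)$ bounds three discs of Maslov index one}\label{sec:discs}

We now prove Proposition~\ref{prop:discs}, which completes the proof of Theorem~\ref{thm:main}. We treat the cylinder and the ball together, by placing $L$ in a closed symplectic manifold $X$.
\begin{itemize}
\item If $L\subset Z(R)$, let $X=S^2\times\TT^2$. The sphere has area $R$ and compactifies the disc $\{\pi|z|^2<R\}$. The torus is made from a large square whose interior contains the $w$-projection of $L$. Put $\Delta=\{\infty\}\times\TT^2$, $F=[S^2\times\mathrm{pt}]$ and $n=1$.
\item If $L\subset B(R)$, let $X=\CP^2$ be the compactification of $B(R)$ by a line $\Delta$. Let $F$ be the class of a line, and put $n=2$.
\end{itemize}
In both cases every spherical class is a multiple of $F$, and
\[
\omega(F)=R,\qquad F\cdot\Delta=1,\qquad 2c_1(F)=2n+2.
\]
By \cite{Gr}, for every compatible almost complex structure there is a holomorphic sphere of class $F$ through any $n$ given points.

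Choose a hyperbolic metric on $L$. Its closed geodesics are non-contractible and non-degenerate, and they have Morse index zero. Fix distinct points $x_1,\dots,x_n\in L$. Stretch the neck along the boundary of a small codisc bundle of $L$ which is disjoint from $\Delta$, keeping $\Delta$ holomorphic.

By the compactness theorem \cite{BEHWZ,CMc}, a sequence of spheres of class $F$ through $x_1,\dots,x_n$ converges to a holomorphic building of genus zero through these points. Its components are punctured spheres in $X\setminus L$, in $T^*L$, or in $\R\times S^*L$. We call them \emph{outer}, \emph{inner} and \emph{neck} components. A non-constant outer component extends to a compact surface with boundary on $L$ and positive $\omega$-area. These areas add up to $R$.

A node would divide the building into two parts, each representing a spherical class. By exactness of $T^*L$, a non-constant part contains a non-constant outer component, so its area is at least $R$. Hence one side of any node is constant. After discarding these constant parts, we have a building without nodes which still passes through the $x_i$. It is connected and has an inner component, so every component has a puncture.

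For a component $u$ with $k(u)$ punctures put
\[
\ind(u)=k(u)-2+\mu(u).
\]
If $u$ is outer, $\mu(u)$ denotes the Maslov index of its class in $H_2(X,L)$. Otherwise $\mu(u)=0$. Because the geodesics have Morse index zero, $\ind(u)$ is the Fredholm index of $u$. This follows from the usual index formula and Viterbo's relation between the Conley--Zehnder, Maslov and Morse indices; see \cite[\S2]{CM}. The components glue to a sphere of class $F$, so
\begin{equation}\label{eq:sums}
\sum_u(2-k(u))=2,\qquad\sum_u\mu(u)=2n+2,\qquad\sum_u\ind(u)=2n.
\end{equation}

We choose the limiting almost complex structures generically, subject to $\Delta$ being holomorphic. Transversality for simple curves then gives two inequalities:
\begin{itemize}
\item a simple punctured curve in $X\setminus L$ has index at least $0$;
\item a simple curve in $T^*L$ through $j\ge1$ of the points $x_i$ has index at least $2j$.
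\end{itemize}
Both inequalities extend to multiple covers. Indeed, if $u$ is a $d$-fold cover of a simple punctured sphere $v$, then $\mu(u)=d\mu(v)$, while $k(u)-2\ge d(k(v)-2)$ by the Riemann--Hurwitz formula. Hence $\ind(u)\ge d\ind(v)$.

No inner or neck component is a plane, since no closed geodesic is contractible. Thus all components have non-negative index. The inner components through the $x_i$ already have total index at least $2n$. By \eqref{eq:sums}, the inner components have total index exactly $2n$, and all other components have index zero. The first equation in \eqref{eq:sums} now gives
\[
\sum_{u\text{ outer}}(2-k(u))=2n+2.
\]
Each summand is at most $1$. So at least $2n+2$ outer components are planes. They have index zero, and hence Maslov index one.

By positivity of intersections and $F\cdot\Delta=1$, at most one outer component meets $\Delta$. We can therefore select $2n+1$ planes in $X\setminus\Delta$. Their total area is less than $R$, because at least one outer component is left over.

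The selected planes give discs in $\C^2$ with boundary on $L$. In the first case we obtain these by lifting to the universal cover of $X\setminus\Delta$. The boundaries of the discs are the required classes $c_1,\dots,c_{2n+1}$. \qed

\section{The optimal constant for $B(R)$ is five}\label{sec:ball}

The chains of \S\ref{sub:closed} become longer as the genus grows, so they do not decide the realization problem in a ball. We do, however, obtain the best possible inequality of the form (3).

\begin{theorem}\label{thm:ball}
Let $N$ be a closed connected non-orientable surface.
\begin{enumerate}
\item[(a)] If $(\mu,a)$ is realized in $B(R)$, then some class $c$ has $\mu(c)=1$ and $0<a(c)<R/5$.
\item[(b)] Suppose that $\chi(N)=-4$, that $\mu$ is a primitive lift of $w_1(N)$, and that $b>0$. Then $(\mu,b\mu)$ is realized in $B(R)$ if and only if $R>5b$.
\end{enumerate}
\end{theorem}

\begin{proof}
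Part (a), and hence necessity in (b), follows from Theorem~\ref{thm:topology} and Proposition~\ref{prop:discs}.

For the converse, take the vertex with vectors $(2,0)$, $(0,2)$, $(-2,-2)$ and join its ends in all three directions. This gives a closed connected surface with $\chi=-4$, on which $p_1,p_2>-2b$ and $p_1+p_2<b+\eta$. Its image under $\Phi_0$ lies in $B(5b+\eta)$ and satisfies $a=b\mu$.

This surface is not a torus, so it is non-orientable. Its Maslov class is primitive by (a). By \S\ref{sec:mcg}, it realizes every pair in (b). Since $\eta$ is arbitrarily small, the claim follows.
\end{proof}

\begin{remark}
By Proposition~\ref{prop:dense}, a pair which is realized in $\C^2$ and has $a(\ker\mu)$ dense is realized in every ball. When $a(\ker\mu)$ is cyclic, we have determined the smallest ball only in the case of Theorem~\ref{thm:ball}(b).
\end{remark}

\section{Relative Gromov width}\label{sec:width}

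The \emph{relative Gromov width} of a Lagrangian surface $L\subset\C^2$ is the supremum of all $R$ for which there is a symplectic embedding $\varphi\colon B(R)\to\C^2$ with $\varphi^{-1}(L)=B(R)\cap\R^2$. The definition in other dimensions is the same. Barraud and Cornea \cite[Conjecture 3.15]{BaC} conjectured a uniruling property which would make this width finite for every closed displaceable Lagrangian.

Finiteness holds for displaceable monotone Lagrangians of minimal Maslov number at least two \cite{BiC,Ch1}. It also holds for orientable surfaces in $\C^2$ \cite{BM,Ch2}. Dimitroglou Rizell \cite{DR} disproved the general conjecture by rescaling exact Lagrangian caps. He also noted that Lin's caps \cite{Lin} give non-orientable counterexamples in $\C^2$. We show that a counterexample can be monotone.

\begin{theorem}\label{thm:width}
There is a closed monotone Lagrangian surface in $\C^2$ with Euler characteristic $-4$ and infinite relative Gromov width.
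\end{theorem}

We start from the following singular surface. Let $M_0$ be the Lagrangian cone obtained by setting $\eps=0$ in \eqref{eq:mobius}.

\begin{theorem}{\normalfont (Lin \cite{Lin}, Nemirovski--Siegel \cite[\S4.3 and \S7]{NS})}\label{thm:singular}
There is a closed orientable surface $\Sigma\subset\C^2$ of genus two which is smooth and Lagrangian away from two points, such that $\lambda$ is exact on its smooth part. Near each of the two points, $\Sigma$ is the cone over a Legendrian knot which is Legendrian isotopic to the link of $M_0$.
\end{theorem}

A contact isotopy of $S^3$ lifts to a Hamiltonian isotopy of $\C^2\setminus\{0\}$ which commutes with dilations. By cutting off such isotopies, we may assume that $\Sigma$ coincides with a translate of $M_0$ near each singular point.

We smooth the two points by M\"obius strips, as in \cite[\S4.3]{NS}, but we choose the accompanying deformation of $\Sigma$ to represent a multiple of the Maslov class. A rescaling argument like that of \cite{DR} then applies to the whole surface.

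\begin{proof}[Proof of Theorem~\ref{thm:width}]
Let $\Sigma_0$ be the compact surface obtained by removing small discs $\{r<r_0\}$ around the two singular points. Choose collars of its boundary circles inside the conical regions. Choose also a Weinstein neighbourhood of a slight enlargement of $\Sigma_0$.

For small $\eps\ge0$, the part of $M_\eps$ over each collar is the graph of a closed $1$-form $\beta_\eps$. This form depends smoothly on $\eps$, and $\beta_0=0$. By \eqref{eq:collar}, its class is the restriction of $\eps\mu$.

Fix a point $x\in\Sigma_0$ outside the collars. Let $\sigma$ be a closed $1$-form on $\Sigma_0$ which represents $\mu$ and vanishes near $x$. On the collars we can write
\[
\beta_\eps-\eps\sigma=dg_\eps,
\]
where $g_\eps$ is smooth in $\eps$ and $g_0=0$. Let $\kappa$ be a function supported in the collars and equal to $1$ near $\partial\Sigma_0$. The graph of
\[
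\eps\sigma+d(\kappa g_\eps)
\]
agrees with the two copies of $M_\eps$ near its boundary. Adding the inner parts of these strips gives a closed Lagrangian surface $L_\eps$ with $\chi(L_\eps)=-2-2=-4$.

Near the former singular points, $L_\eps$ coincides with the embedded strips. Elsewhere it converges smoothly to $\Sigma$ as $\eps\to0$. Thus, for some $\eps_0>0$, the surfaces $L_\eps$ with $0<\eps<\eps_0$ form a smooth family of embedded surfaces.

Since $\Sigma_0$ is exact, $a=\eps\mu$ on the graphical part of $L_\eps$. Restriction to this part is injective on $H^1(\,\cdot\,;\R)$, so $a=\eps\mu$ on all of $L_\eps$. The rescaled surfaces $\eps^{-1/2}L_\eps$ are therefore monotone, with $a=\mu$. They form a Lagrangian isotopy with constant Liouville class, so they are all Hamiltonian isotopic. In particular, they have the same relative Gromov width.

For small $\eps$, the surface $L_\eps$ coincides with $\Sigma$ in a fixed neighbourhood of $x$ in $\C^2$. By the relative Darboux theorem, its width is at least some $R_0>0$ which is independent of $\eps$. The common width of the rescaled surfaces is thus at least $R_0/\eps$ for all small $\eps$, and so it is infinite.
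\end{proof}

\begin{remark}
A product of $k$ copies of this surface is a monotone Lagrangian in $\C^{2k}$. It also has infinite width, since a product of balls of capacity $R$ contains the ball of capacity $R$. We do not know whether every closed non-orientable Lagrangian surface in $\C^2$ has infinite width.
\end{remark}

\end{document}
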